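\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsfonts,amssymb,amsthm,amsmath,cite}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rn}{\R^n}
\newcommand{\Kn}{{\mathcal K}^n}
\newcommand{\Koin}{\Kn_{(o)}}
\newcommand{\Cn}{{\mathcal C}^n}
\newcommand{\Ha}{{\mathcal H}^{n-1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SLn}{\operatorname{SL}(n)}
\newcommand{\oZ}{\operatorname{Z}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
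\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{Volume, Polar Volume and a Projective Hadwiger Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
All continuous, projectively invariant functionals of two nested convex bodies that are valuations in each body are classified. In every dimension $n\geq 3$ they form a six-dimensional space, which contains the Euler characteristic and the volume and surface area of Funk geometry. If distributions are admitted, the dimension is $2n$.
\bigskip

\noindent 2020 AMS subject classification: 52B45 (52A20, 53A20, 53C60, 53C65).
\end{abstract}

\section{Introduction and Statement of the Main Result}
A function $\mu$ on a family of sets is a \emph{valuation} if
$$\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)$$
as soon as all four sets belong to the family. A basic problem in any geometry is to find the continuous valuations that are invariant under its group. For Euclidean geometry and the space $\Kn$ of non-empty compact convex subsets (convex bodies) of $\Rn$, Hadwiger \cite{hadwiger} showed that they are spanned by the intrinsic volumes $V_0,\ldots,V_n$. The spherical and hyperbolic cases were settled only recently \cite{knoerr_sphere,knoerr_hyp,wang_wu}. In centro-affine geometry one works with the set $\Koin$ of bodies having the origin as an interior point. Write $K^*$ for the polar body of $K\in\Koin$ and $V_n^*(K)=V_n(K^*)$.

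\begin{theorem}[Haberl \& Parapatits \cite{haberl_parapatits}]
For $n\geq2$, the continuous, $\SLn$ invariant valuations $\Koin\to\R$ are the linear combinations of $V_0$, $V_n$ and $V_n^*$.
\end{theorem}

Mussnig \cite{mussnig} found analogs of these three quantities on finite, coercive, convex functions, and proved that they account for all non-negative, continuous, $\SLn$ and translation invariant valuations there.

Each of the geometries above arises from projective geometry by fixing an ``absolute''. In the affine case it is the hyperplane at infinity, which gives rise to volume. Polar volume comes in the same way from fixing a point. In this paper we solve the classification problem for projective geometry itself. A single convex body has only constant continuous invariants, because it can be contracted to a point. We therefore let the absolute be a second convex body, as in the geometries of Funk and Hilbert, and treat both bodies alike.

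Let $\Cn$ be the set of closed convex cones in $\R^{n+1}$ that are different from $\{0\}$ and contain no line, with the Hausdorff metric on their traces on the unit sphere. We call $(C,D)\in\Cn\times\Cn$ a \emph{nested pair} if $X\cdot Y>0$ for all non-zero $X\in C$ and $Y\in D$. This says that, in projective space, $C$ lies in the interior of the dual of $D$. A function $\oZ$ on nested pairs is a \emph{bivaluation} if it is a valuation in each argument. It is \emph{projectively invariant} if
$$\oZ(hC,h^{-t}D)=\oZ(C,D)\qquad\text{for all }h\in\GL(n+1).$$
We identify $K\in\Kn$ with the cone $\pos(\{1\}\times K)$. Every nested pair is equivalent to a pair $(K,M)$ of convex bodies with $1+x\cdot y>0$ on $K\times M$. For $L\in\Koin$, the pair $(K,-L^*)$ is nested exactly if $K$ lies in the interior of $L$.

The first example is the \emph{Funk volume}
$$W_n(K,M)=\int_K\int_M\frac{\dd y\dd x}{(1+x\cdot y)^{n+1}},\qquad\text{so that}\qquad W_n(K,-L^*)=\int_K V_n^*(L-x)\dd x.$$
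Up to a constant, it is the Holmes--Thompson volume of $K$ in the Funk metric of $L$. It combines volume and polar volume, since $r^{-n}W_n(rK,-L^*)\to V_n(K)V_n^*(L)$ as $r\to0$.

\begin{theorem}[Faifman \cite{faifman}]
\label{thm:faifman}
For smooth, strictly convex bodies $K\subset\operatorname{int}L$, the Holmes--Thompson volumes of $K$ and of $\partial K$ in the Funk metric of $L$ are invariant under projective maps and under projective duality.
\end{theorem}

To describe the remaining invariants, let $N(K)$ be the normal cycle of $K$. It consists of the pairs $(x,u)$ of a boundary point and an outer unit normal. For $(x,u)\in N(K)$ and $(y,v)\in N(M)$ put
\begin{equation}
\label{eq:st}
s=1+x\cdot y,\qquad t=u\cdot v+(x\cdot u)(y\cdot v),\qquad \alpha=d_1d_2\log s,\qquad\beta=d_1d_2t,
\end{equation}
where $d_1$ and $d_2$ are the exterior derivatives in $(x,u)$ and in $(y,v)$. Let $W_0=1$ and, for $1\leq k\leq n-1$ and $m=n-1-k$,
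\begin{equation}
\label{eq:W}
W_k(K,M)=-\frac{(2\pi i)^{k-n}}{k!\,m!}\int_{N(K)}\int_{N(M)}\log^{(m)}(t+i0)\;\alpha^k\beta^m.
\end{equation}
Here $\log^{(m)}(t+i0)$ is the $m$-th distributional derivative of $\log|t|+i\pi\mathbf 1_{\{t<0\}}$. The integral makes sense if $M$ is smooth and positively curved. We show in Section~\ref{se:W} that $W_{n-1}$ and $W_{n-2}$ extend continuously to all nested pairs. Our main result is the following.

\begin{theorem*}
For $n\geq3$, a real-valued function $\oZ$ on nested pairs in $\Cn\times\Cn$ is a continuous, projectively invariant bivaluation if and only if there are $c_0,c_n\in\R$ and $c_{n-2},c_{n-1}\in\C$ such that
$$\oZ=c_0+\Re(c_{n-2}W_{n-2})+\Re(c_{n-1}W_{n-1})+c_nW_n.$$
The constants are unique. For $n=2$, the same holds with the second term omitted.
\end{theorem*}

No homogeneity, sign or smoothness is assumed. As a consequence, the duality in Theorem~\ref{thm:faifman} is forced by the axioms, and the Funk volume is characterized.

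\begin{corollary*}
Let $n\geq 2$ and let $\oZ$ be a continuous, projectively invariant bivaluation. Then $\oZ(C,D)=\oZ(D,C)$ for every nested pair. If $\oZ$ is non-negative and vanishes whenever $C$ has empty interior, then it is a non-negative multiple of the Funk volume.
\end{corollary*}

The functionals $W_k$ of lower degree exist for all pairs after averaging over the group. They are \emph{generalized bivaluations} in the sense of Section~\ref{se:pairs}, and we classify these as well.

\begin{theorem}
\label{thm:general}
For $n\geq1$, the space of real generalized bivaluations has dimension $2n$. A basis is formed by $W_0$, $W_n$ and the real and imaginary parts of $W_1,\ldots,W_{n-1}$.
\end{theorem}

\begin{remark}
For bodies with interior points, Lemma~\ref{le:identity} gives
\begin{equation}
\label{eq:area}
W_{n-1}(K,M)=\frac{i}{2\pi}\int_{\partial K}\int_{\partial M}\frac{t\log(t+i0)}{s^n}\dd\Ha(y)\dd\Ha(x).
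\end{equation}
The real part is a multiple of the Funk surface area. The imaginary part, with kernel $t\log|t|$, vanishes on lower-dimensional bodies.
\end{remark}

\begin{remark}
By Lemma~\ref{le:weyl}, $W_k$ reduces to the $k$-dimensional Funk volume on $k$-dimensional bodies. Thus (\ref{eq:W}) is an explicit formula, symmetric in the two bodies, for intrinsic volumes in Funk geometry. For Holmes--Thompson intrinsic volumes of smooth projective Finsler metrics see \cite{alvarez_fernandes,bernig}.
\end{remark}

The closest earlier classification is due to Ludwig \cite{ludwig}, who showed that the Holmes--Thompson area is the only Minkowski area on normed spaces that is a bivaluation. We analyze a valuation through its leading coefficient under dilations, following Alesker \cite{alesker}, and we first smooth it by a group action, as Knoerr \cite{knoerr_sphere} does for polytopes. Invariant valuations that exist only as distributions, and complex-valued intrinsic volumes, also occur for indefinite metrics \cite{alesker_faifman,bfs}.

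\section{Valuations on Convex Bodies}
We use \cite{schneider} for standard facts. A valuation is \emph{simple} if it vanishes on bodies with empty interior, and valuations are $0$ on the empty set. A simple valuation $\mu$ is additive under hyperplane cuts. Hence $\sum c_j\mu(P_j)=0$ for polytopes $P_j$ with $\sum c_j\mathbf 1_{P_j}=0$ almost everywhere. Let $S_K$ be the surface area measure of $K$.

\begin{theorem}[Klain \cite{klain}, Schneider \cite{schneider_simple}]
\label{thm:KS}
Every simple, continuous, translation invariant valuation on $\Kn$ has the form $K\mapsto cV_n(K)+\int f\dd S_K$ with a constant $c$ and an odd continuous function $f$ on $S^{n-1}$.
\end{theorem}

We need a version of this without translation invariance. The difference identity in the next proof is a form of the relations between virtual polytopes in \cite{pukhlikov_khovanskii}.

\begin{lemma}
\label{le:exp}
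Let $z\in\Rn$ and let $\psi:\Kn\to\C$ be a simple, continuous valuation with $\psi(K+a)=e^{ia\cdot z}\psi(K)$ for all $a\in\Rn$. Then $r\mapsto\psi(rK)$ is smooth on $[0,\infty)$, its derivatives are continuous in $(r,K)$, and those of order less than $n-1$ vanish at $0$. For $K\subset[-1,1]^n$ and $0\leq r\leq1$,
$$\Big|\frac{\mathrm d^j}{\mathrm d r^j}\psi(rK)\Big|\leq c_{n,j}(1+|z|)^j\|\psi\|,\qquad\text{where }\|\psi\|=\sup\nolimits_{L\subset[-1,1]^n}|\psi(L)|.$$
\end{lemma}
\begin{proof}
Put $f_K(r)=(\sgn r)^n\psi(rK)$ for $r\in\R$. This is continuous in $(r,K)$. By scaling we may assume $K\subset[-1,1]^n$. Cutting $rK$ along a grid gives $|f_K(r)|\leq(1+|r|)^n\|\psi\|$.

Let $K$ be an $n$-simplex with vertices $p_0,\ldots,p_n$. Use the coordinates $\lambda\in\R^{n+1}$ on $\R\times\Rn$ given by $(r,x)=\sum\lambda_j(1,p_j)$, and set
$$\Lambda(\lambda)=\prod_{j=0}^n\mathbf 1_{\{\lambda_j>0\}}-\prod_{j=0}^n\big(-\mathbf 1_{\{\lambda_j<0\}}\big).$$
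For fixed $r$, this equals $(\sgn r)^n\mathbf 1_{rK}(x)$ for almost all $x$. Take a backward difference with step $\e>0$ in each $\lambda_j$. Off finitely many hyperplanes, both products become the indicator function of $(0,\e)^{n+1}$, so the result is zero. Applying $\psi$ gives
$$\prod_{j=0}^n\big(1-e^{i\e p_j\cdot z}U_\e\big)f_K=0,\qquad\text{where }U_\e f(r)=f(r-\e).$$
Divide by $\e^{n+1}$ and let $\e\to0$. Then $\prod_j(\frac{\mathrm d}{\mathrm dr}-ip_j\cdot z)f_K=0$ as distributions. So $f_K$ is an exponential polynomial with frequencies in $[-R,R]$, where $R=1+\sqrt n|z|$.

Fix a Schwartz function $\vartheta$ whose Fourier transform is $1$ near $[-1,1]$. It follows that
$$f_K(r)=\int_\R f_K(r')\,R\,\vartheta(R(r-r'))\dd r'.$$
This identity extends to polytopes by additivity and to all $K$ by dominated convergence. It gives the smoothness, the continuity and the bounds. The $j$-th Taylor coefficient of $f_K$ at $0$ is a simple, continuous valuation that is homogeneous of degree $j$. The first one that is not identically zero is translation invariant, because $f_{K+a}(r)=e^{ira\cdot z}f_K(r)$. By Theorem~\ref{thm:KS}, its degree is at least $n-1$.
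\end{proof}

Let $\Omega\subset\Rn$ be open and convex. A valuation $\mu$ on the convex bodies in $\Omega$ is \emph{translation smooth} if $a\mapsto\mu(K+a)$ is smooth and all its derivatives, including that of order zero, are continuous in $(a,K)$.

\begin{lemma}
\label{le:expansion}
Let $\mu$ be simple and translation smooth. There are continuous functions $\mu_{n-1},\mu_n$ on $\Omega\times\Kn$ such that, locally uniformly in $(x,K)$,
$$\mu(x+rK)=r^{n-1}\mu_{n-1}(x,K)+r^n\mu_n(x,K)+O(r^{n+1})\qquad\text{as }r\to0^+.$$
The local bounds for the coefficients and the remainder depend on $\mu$ only through the suprema of finitely many derivatives over the bodies in a compact subset of $\Omega$. If $\mu\neq0$, then the two coefficients do not both vanish identically, and the first non-zero one is translation invariant in $K$.
\end{lemma}
\begin{proof}
Let $P\subset\Omega$ be a cube centered at $x_0$, and let $\vartheta$ be a smooth function with integral $1$ and support in a small ball about $0$. The valuation
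$$\tilde\mu(K)=\int\mu(K\cap(P+b))\,\vartheta(b)\dd b$$
on $\Kn$ is simple and continuous, and it agrees with $\mu$ on bodies near $x_0$. Since
$$\tilde\mu(K+a)=\int\mu\big((K\cap(P+b))+a\big)\,\vartheta(a+b)\dd b,$$
the function $a\mapsto\tilde\mu(K+a)$ is smooth with compact support. Hence
$$\psi_z(K)=\int\tilde\mu(K+a)e^{-ia\cdot z}\dd a$$
satisfies the assumptions of Lemma~\ref{le:exp}, and $\|\psi_z\|$ decays faster than any power of $|z|$. Now $\tilde\mu(x+rK)=(2\pi)^{-n}\int e^{ix\cdot z}\psi_z(rK)\dd z$, and Taylor's formula gives the expansion with the stated bounds.

Suppose that both coefficients vanish. A grid of mesh $r$ cuts a body in $\Omega$ into $O(r^{-n})$ pieces, on each of which $\mu$ is $O(r^{n+1})$. Thus $\mu=0$. The last claim follows from $x+r(K+a)=(x+ra)+rK$.
\end{proof}

\section{Nested Pairs and Normal Cycles}
\label{se:pairs}
Write $G=\GL(n+1)$. For $C,D\in\Cn$, let $G_{C,D}$ be the open set of $g\in G$ for which $(gC,D)$ is nested. Functions on $G$ are regarded as distributions by means of Haar measure. A \emph{generalized bivaluation} $\oZ$ assigns to all $C,D\in\Cn$ a distribution $\oZ[C,D]$ on $G_{C,D}$, subject to two conditions.
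\begin{itemize}
\item[(i)] $\oZ[hC,h'D](g)=\oZ[C,D](h'^{\,t}gh)$ for all $h,h'\in G$.
\item[(ii)] For each test function $\rho$ on $G$, the map $(C,D)\mapsto\langle\oZ[C,D],\rho\rangle$ is a continuous bivaluation on the open set of pairs with $\operatorname{supp}\rho\subset G_{C,D}$.
\end{itemize}
Projective invariance is thus part of the definition. A continuous, projectively invariant bivaluation $\oZ$ gives a generalized one by $\oZ[C,D](g)=\oZ(gC,D)$, and we call the generalized bivaluations of this form \emph{continuous}. By (i), a generalized bivaluation is determined by the germs at the identity $I$ of the distributions $\oZ[K,M]$ for nested $K,M\in\Kn$. Translations of $K$ or $M$ can be moved onto $\rho$, so $\langle\oZ[K,M],\rho\rangle$ is translation smooth in each argument.

We recall some properties of normal cycles for $n\geq 2$; see \cite{rataj_zahle,alesker_fu}. The set $N(K)\subset\Rn\times S^{n-1}$ is a closed Lipschitz $(n-1)$-manifold, oriented like the boundary of a parallel body of $K$. Its measure is locally bounded in $K$. Integration of a smooth form over $N(K)$ is a continuous valuation, and exact forms give zero. At almost every $(x,u)\in N(K)$ there are a positive orthonormal basis $u,w_1,\ldots,w_{n-1}$ of $\Rn$ and numbers $a_j,b_j\geq0$ such that the vectors $(a_jw_j,b_jw_j)$ form a positive orthonormal basis of the tangent space. For $A\subset\{1,\ldots,n-1\}$ put
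$$\kappa_A=\prod_{j\in A}b_j\prod_{j\notin A}a_j.$$
The same data for $M$ carry a prime.

The normal cycle is a projective notion. Put
$$X=(1,x),\qquad\xi=(x\cdot u,-u),\qquad Y=(1,y),\qquad\eta=(y\cdot v,-v).$$
Then $N(K)$ becomes the set of pairs of rays spanned by $X$ in the cone and $\xi$ in the dual cone with $X\cdot\xi=0$. This defines $N(C)$ for all $C\in\Cn$. The map $(X,\xi)\mapsto(gX,g^{-t}\xi)$ takes $N(C)$ to $N(gC)$ and changes the orientation by $\sgn\det g$. The functions in (\ref{eq:st}) are $s=X\cdot Y$ and $t=\xi\cdot\eta$.

On the product of two manifolds we use double forms, multiplied by the rule $(\phi\otimes\psi)(\phi'\otimes\psi')=(\phi\wedge\phi')\otimes(\psi\wedge\psi')$. Then $d_1$ and $d_2$ commute, and so do any two forms of bidegrees $(j,j)$ and $(l,l)$. We write $\iint$ for the integral over $N(K)\times N(M)$.

Let $Q=I+xy^t$, so that $\det Q=s$ and $t=u^tQv$. For $0\leq m\leq n-1$ define
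$$\gamma_m=s^{m-n}\sum_{|A|=|B|=m}\det Q_{AB}\;(\iota_A\iota_u\,dx_1\wedge\cdots\wedge dx_n)\otimes(\iota_B\iota_v\,dy_1\wedge\cdots\wedge dy_n).$$
Here $A,B\subset\{1,\ldots,n\}$, and $\iota_A$ is contraction with the basis vectors indexed by $A$. The form $\gamma_m$ does not depend on the positive orthonormal bases used in the two factors. Put $w_0=u$, $w_0'=v$ and $q=(w_j^tQw_l')_{j,l=0}^{n-1}$.

\begin{lemma}
\label{le:identity}
Let $k+m=n-1$. On $N(K)\times N(M)$, the form $\gamma_m\beta^m/m!$ defines a non-negative measure $\nu_m$ with density
\begin{equation}
\label{eq:density}
s^{m-n}\sum_{|A|=|B|=m}\kappa_A\kappa_B'(\det q_{AB})^2,
\end{equation}
where $A,B\subset\{1,\ldots,n-1\}$. We have $\alpha^{n-1}/(n-1)!=t\gamma_0$ there. For $m\geq1$ and smooth $F:\R\to\C$,
\begin{equation}
\label{eq:parts}
\iint F''(t)\frac{\alpha^k\beta^m}{k!\,m!}=\iint\big(tF''(t)+mF'(t)\big)\dd\nu_m-\iint F(t)\frac{(d_1d_2\gamma_m)\beta^{m-1}}{(m-1)!}.
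\end{equation}
\end{lemma}
\begin{proof}
Since $u\cdot dx$ and $v\cdot dy$ vanish on the normal cycles, we have there
$$\alpha=s^{-1}dx^t\,Q^{-t}dy,\qquad\beta=du^t\,Q\,dv,\qquad d_1t=du^t\,Qv,\qquad d_2t=u^tQ\,dv.$$
Evaluation on the tangent bases gives (\ref{eq:density}). By Jacobi's formula for the minors of the inverse of $q$, the density of $\alpha^k\beta^m/(k!\,m!)$ is
$$s^{-k-1}\sum_{|A|=|B|=m}\kappa_A\kappa_B'\det q_{AB}\,\det q_{\{0\}\cup A,\{0\}\cup B}.$$
The last determinant is $t$ if $m=0$, and $t\det q_{AB}-q_{0B}\operatorname{adj}(q_{AB})q_{A0}$ otherwise. So for $m\geq1$,
\begin{equation}
\label{eq:algebra}
\frac{\alpha^k\beta^m}{k!\,m!}=\gamma_m\Big(t\,\frac{\beta^m}{m!}-d_1t\,d_2t\,\frac{\beta^{m-1}}{(m-1)!}\Big).
\end{equation}
Multiply by $F''(t)$ and substitute $F''(t)\,d_1t\,d_2t=d_1d_2F(t)-F'(t)\beta$. Since $d_1\beta=d_2\beta=0$, Stokes' theorem in both variables yields (\ref{eq:parts}).
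\end{proof}

\section{Bivaluations on Nested Pairs}
\label{se:W}
\subsection{Funk Intrinsic Volumes}
The kernel $(X\cdot Y)^{-n-1}$ is homogeneous of degree $-n-1$ in each variable, so $W_n$ is projectively invariant. It is clearly a continuous bivaluation. Now let $1\leq k\leq n-1$ and $m=n-1-k$, and denote the integrand of (\ref{eq:W}), including the constant, by $\omega_k$. Let $W_k^\e$ be the integral with $t+i\e$ in place of $t+i0$, where $\e>0$. It is a continuous bivaluation on nested pairs in $\Kn\times\Kn$.

\begin{lemma}
\label{le:exist}
There is a complex generalized bivaluation $W_k$ such that, for nested $K,M\in\Kn$, the functions $g\mapsto W_k^\e(gK,M)$ converge to the distribution $W_k[K,M]$ near $I$ as $\e\to0$.
\end{lemma}
\begin{proof}
The form $\alpha$ does not depend on the vectors $X,Y$ chosen on the rays. Multiply $\xi$ by a smooth function $a>0$ of the first variable. Then $t$ becomes $at$ and $\beta$ becomes $a\beta+d_1a\,d_2t$. So $\omega_k$ changes by a constant multiple of
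\begin{equation}
\label{eq:gauge}
d_2\big(\log^{(m-1)}(t+i0)\,d_1\log a\;\alpha^k\beta^{m-1}\big)\qquad\text{or}\qquad d_2\big(\log a\;d_1\log s\;\alpha^{k-1}\big),
\end{equation}
according as $m\geq1$ or $m=0$. Rescaling $\eta$ adds a $d_1$-exact term in the same way.

For a test function $\rho$ on $G_{C,D}$ define
$$\langle W_k[C,D],\rho\rangle=\int_{N(C)}\int_{N(D)}\int_G\rho(g)\,\sgn(\det g)\,(g\times\mathrm{id})^*\omega_k\dd g,$$
using any smooth choice of vectors on the rays. For non-zero $\xi$ and $\eta$, the function $g\mapsto g^{-t}\xi\cdot\eta$ has no critical points. The inner integral is therefore a smooth double form near $N(C)\times N(D)$. It depends continuously on $\rho$ and is the limit of the forms obtained with $t+i\e$. This gives (ii) and the convergence. The averages of the terms (\ref{eq:gauge}) are smooth and exact, so the choice of vectors is irrelevant, even if it depends on $g$. The simultaneous action of $(h,h^{-t})$ preserves $X\cdot Y$ and $\xi\cdot\eta$, and the two changes of orientation cancel. This gives (i).
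\end{proof}

Call $M\in\Kn$ \emph{smooth} if its boundary is $C^\infty$ with positive curvature. In this case $N(M)$ is parametrized by $v\in S^{n-1}$. As a $1$-homogeneous function of $v$, the function $t$ has gradient $Q^tu\neq0$, and this vector is tangent to the sphere where $t=0$. Hence $\int_{N(M)}\omega_k$ is a smooth form in $(x,u)$, and (\ref{eq:W}) defines a number $W_k(K,M)$. Near $I$, the distribution $W_k[K,M]$ is then the continuous function $W_k(gK,M)=W_k(K,g^tM)$.

Let $\pr$ be the projection that deletes the last coordinate. An upper index will indicate the dimension.

\begin{lemma}
\label{le:weyl}
If $(K,M)$ is nested, $K\subset\R^{n-1}$ and $M$ is smooth, then $W_k^{(n)}(K,M)=W_k^{(n-1)}(K,\pr M)$ for $1\leq k\leq n-1$.
\end{lemma}
\begin{proof}
The cycle $N(K)$ consists of the two sheets $K\times\{\pm e_n\}$ and of a part parametrized, with its orientation, by $N'(K)\times\R$. Here $N'$ is the normal cycle in $\R^{n-1}$, and $((x,u'),\tau)$ corresponds to the normal direction $u'+\tau e_n$ at $x$.

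If $m=0$, only the sheets contribute, and on them $t=\pm v_n$. By Lemma~\ref{le:identity},
$$W_{n-1}^{(n)}(K,M)=\frac12\int_K\int_{\partial M}\frac{|v_n|}{s^n}\dd\Ha(y)\dd x=\int_K\int_{\pr M}\frac{\dd y\dd x}{s^n},$$
as claimed.

Let $m\geq1$. Now the sheets do not contribute, because $\xi$ is constant on them. We replace $M$ by $g^tM$ and $\eta$ by $g^{-1}\eta$, and average over $g$ near $I$ with a test function. By continuity it suffices to prove the averaged identity. By (\ref{eq:gauge}), the smooth form obtained by integration in the second variable is unchanged if we use $\xi=(x\cdot u',-u'-\tau e_n)$. Then $t=a+\tau b$, where $a=(x\cdot u',-u')\cdot\eta$ and $b=(0,-e_n)\cdot\eta$. Moreover, $\beta=\beta'+d\tau\,d_2b$ with $\beta'=d_1d_2a$. Only terms containing $d\tau$ survive, so the integral over $|\tau|\leq R$ equals
\begin{equation}
\label{eq:truncated}
-(2\pi i)^{k-n}\int_{N'(K)}\int_{N(g^tM)}\partial_a^{m-1}E_R(a,b)\,\frac{\alpha^k\beta'^{\,m-1}}{k!\,(m-1)!}\,d_2b,
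\end{equation}
where $E_R(a,b)=\int_{-R}^R(a+\tau b+i0)^{-1}\dd\tau$. As $R\to\infty$, we have in the sense of distributions on $\R^2$
$$E_R(a,b)-E_R(i,b)=-i\int_0^\infty\frac{e^{i\lambda a}-e^{-\lambda}}{\lambda}\,\frac{2\sin(\lambda Rb)}{b}\dd\lambda\;\longrightarrow\;2\pi i\,\delta(b)\Big(\log(a+i0)-\frac{i\pi}2\Big).$$
Terms depending only on $b$ do not affect (\ref{eq:truncated}). This is clear for $m\geq2$, and for $m=1$ it holds because $\alpha^k$ is $d_1$-exact. Since $g\mapsto(a,b)$ is a submersion, we may pass to the limit in the average of (\ref{eq:truncated}). The factor $\delta(b)\,d_2b$ restricts the inner integral to the points with $v_n=0$. This submanifold is mapped by $\pr$ diffeomorphically onto $N'(\pr g^tM)$, with the correct orientation. Under this map $a$, $\alpha$ and $\beta'$ become the objects $t$, $\alpha$ and $\beta$ of dimension $n-1$, up to the choice of $\eta$ on its ray. So the limit is the average of $W_k^{(n-1)}(K,\pr g^tM)$.
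\end{proof}

\subsection{Continuity in Degrees $n-1$ and $n-2$}
Formula (\ref{eq:parts}) reduces the pole in $W_{n-2}$ to a logarithm. The next estimate shows that this logarithm is uniformly integrable.

\begin{lemma}
\label{le:sublevel}
On each compact set of nested pairs in $\Kn\times\Kn$ there is a constant $c$ such that $\nu_1(\{|t|\leq\e\})\leq c\,\e^{1/(2n+4)}$ for $0<\e<1$.
\end{lemma}
\begin{proof}
Below, $c$ depends only on $n$ and the compact set. Put $\xi_j=(x\cdot w_j,-w_j)$ and $\eta_l=(y\cdot w_l',-w_l')$, so that $q_{jl}=\xi_j\cdot\eta_l$. We first show that for unit vectors $z=(z_0,z')\in\R^{n+1}$ and $r>0$,
\begin{equation}
\label{eq:slab}
\int_{N(K)\cap\{|z\cdot\xi|\leq r\}}\sum_{j=1}^{n-1}\kappa_{\{j\}}(z\cdot\xi_j)^2\dd\Ha\leq cr.
\end{equation}
Let $\zeta=z_0x-z'$ and $\theta=\iota_\zeta\iota_u\,dx_1\wedge\cdots\wedge dx_n$. Then $z\cdot\xi=\zeta\cdot u$ and $z\cdot\xi_j=\zeta\cdot w_j$, and the integrand is the density of $d(z\cdot\xi)\wedge\theta$ on $N(K)$. Choose a smooth non-decreasing function $F$ with $F'=1$ on $[-r,r]$ and $|F|\leq2r$. The left side of (\ref{eq:slab}) is at most
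$$\int_{N(K)}dF(z\cdot\xi)\wedge\theta=-\int_{N(K)}F(z\cdot\xi)\,d\theta\leq cr.$$
The same estimate holds for $M$.

For a subspace $H\subset\R^{n+1}$ with orthogonal projection $P_H$, let
$$A_H=\{|P_H\xi|\leq(n+1)\sqrt\e,\ |P_{H^\perp}\eta|\leq\sqrt\e\}.$$
We have $q_{jl}^2\leq c(|P_H\xi_j|^2+|P_{H^\perp}\eta_l|^2)$. Applying (\ref{eq:slab}) to orthonormal bases of $H$ and $H^\perp$ gives
\begin{equation}
\label{eq:AH}
\nu_1(A_H)\leq c\sqrt\e.
\end{equation}

We now cover most of $\{|t|\leq\e\}$ by a few sets $A_H$. Given $\xi$ and $\eta^0,\ldots,\eta^J$, let $S=\{j:|\xi\cdot\eta^j|\leq\e\}$. For $T\subset S$, let $[T]$ be the $|T|$-dimensional volume of the parallelepiped spanned by the $\eta^j$ with $j\in T$, where $[\emptyset]=1$. Choose $T$ maximizing $\e^{-|T|/2}[T]$, and let $H$ be the span of these vectors. Then $|T|\leq n+1$. By maximality, each $\eta^j$ with $j\in S$ is within distance $\sqrt\e$ of $H$. Also, each $\eta^j$ with $j\in T$ has distance at least $\sqrt\e$ from the span of the other chosen vectors. The dual basis of $H$ thus consists of vectors of length at most $\e^{-1/2}$, and $|P_H\xi|\leq(n+1)\sqrt\e$. So $(\xi,\eta^j)\in A_H$ for all $j\in S$.

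Call $j\in S$ \emph{exceptional} if $(\xi,\eta^j)$ lies in no $A_H$ with $H$ spanned by at most $n+1$ of the vectors $\eta^l$, $l\neq j$. Every exceptional index belongs to $T$. Now choose $\xi,\eta^0,\ldots,\eta^J$ independently, according to the normalized Hausdorff measures on $N(K)$ and $N(M)$. By symmetry, $0$ is exceptional with probability at most $(n+1)/(J+1)$. Fix $\eta^1,\ldots,\eta^J$ for which the conditional probability obeys the same bound. They span at most $(J+1)^{n+1}$ subspaces. Since $\nu_1$ has bounded density, (\ref{eq:AH}) gives
$$\nu_1(\{|t|\leq\e\})\leq c\big(J^{-1}+J^{n+1}\sqrt\e\big).$$
Take $J=\lceil\e^{-1/(2n+4)}\rceil$.
\end{proof}

\begin{proposition}
\label{pr:cont}
For $k\geq n-2$, the generalized bivaluation $W_k$ is continuous, and $W_k(C,D)=W_k(D,C)$.
\end{proposition}
\begin{proof}
We may assume $1\leq k\leq n-1$. We claim that $W_k^\e$ converges locally uniformly on nested pairs in $\Kn\times\Kn$. For $k=n-1$, this holds because the integrand is a multiple of $t\log(t+i\e)\gamma_0$. For $k=n-2$, apply (\ref{eq:parts}) to $F_\e(t)=(t+i\e)\log(t+i\e)-t$. This gives
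$$4\pi^2W_{n-2}^\e(K,M)=\iint\Big(\frac t{t+i\e}+\log(t+i\e)\Big)\dd\nu_1-\iint F_\e(t)\,d_1d_2\gamma_1.$$
The first integral converges locally uniformly by Lemma~\ref{le:sublevel}. The second does so because $F_\e$ converges uniformly on bounded intervals.

The limit is a continuous bivaluation, symmetric in $K$ and $M$. By Lemma~\ref{le:exist} and (i), every $W_k[C,D]$ is a continuous function, and $W_k(C,D)=W_k[C,D](I)$ is a projectively invariant extension of the limit.
\end{proof}

\subsection{Discontinuity in Degree $n-3$}
\begin{proposition}
\label{pr:discont}
For $n\geq4$ and $c\in\C\setminus\{0\}$, the generalized bivaluation $\Re(cW_{n-3})$ is not continuous.
\end{proposition}
\begin{proof}
Let $B^2$ be the unit disc in $\C=\R^2$, and define $K,M\in\Koin$ by
$$K^*=3B^2\times2B^2\times[-2,2]^{n-4},\qquad M^*=B^2\times B^2\times[-1,1]^{n-4}.$$
The pair is nested, since $|x\cdot y|\leq\frac12$ on $K\times M$. We claim that $\{t=0\}$ is a null set of $N(K)\times N(M)$ and that
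\begin{equation}
\label{eq:saddle}
\nu_2(\{|t|\leq\e\})\geq c_1\,\e\log(1/\e)
\end{equation}
for small $\e$ and some $c_1>0$.

Put $p=u/(x\cdot u)\in\partial K^*$, $p'=v/(y\cdot v)\in\partial M^*$ and $\ell=(x\cdot u)(y\cdot v)>0$. Then $t=\ell(1+p\cdot p')$. Divide each disc into its interior and its boundary, and each cube into relatively open faces. Up to null sets, this divides both normal cycles into finitely many connected analytic pieces. Rotating the first disc shows that $1+p\cdot p'$ is not constant on any product of two pieces. Hence $\{t=0\}$ is null.

Choose vertices $z,z'$ of the two cubes with $z\cdot z'\in\{0,-2\}$, and consider the pieces on which
$$p=(3e^{i\phi_1},2e^{i\phi_2},z),\qquad p'=(e^{i\phi_1'},e^{i\phi_2'},z').$$
With $\theta_j=\phi_j-\phi_j'$, we have $1+p\cdot p'=\pm1+3\cos\theta_1+2\cos\theta_2$. This function of $(\theta_1,\theta_2)$ has a non-degenerate saddle with value $0$ at $(\pi,0)$ or at $(0,\pi)$. For fixed $p$, the point $x$ runs through a face of dimension $n-3$. We may take for $w_1,w_2$ the tangent directions of the two circles. They are orthogonal to $x$, and $\kappa_{\{1,2\}}>0$. The same applies to $M$. By (\ref{eq:density}), the density of $\nu_2$ is a positive continuous multiple of $\cos^2\theta_1\cos^2\theta_2$, which is positive at the saddle. Near a non-degenerate saddle with value $0$, the set where a function of two variables has modulus at most $\e$ has area of order $\e\log(1/\e)$. This proves (\ref{eq:saddle}).

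Let an index $r$ denote pull-back under $(x,u)\mapsto(rx,u)$. The objects $t_r=u\cdot v+r\ell$, $\alpha_r$, $\beta_r$ and $\gamma_{2,r}$ are rational in $r$. For complex $r$ near $1$ with $\Im r>0$, the function
$$\Phi(r)=\iint t_r^{-2}\,\frac{\alpha_r^{n-3}\beta_r^2}{2(n-3)!}$$
is holomorphic and of order $O((\Im r)^{-2})$. Identity (\ref{eq:algebra}) persists for complex $r$, so the proof of (\ref{eq:parts}) applies with $F=\log$. It gives
$$\Phi(r)=-\frac12\iint t_r^{-1}\gamma_{2,r}\beta_r^2+\iint\log t_r\;(d_1d_2\gamma_{2,r})\beta_r.$$
Let $r=1+i\e$. The second integral is $o(\log(1/\e))$ by dominated convergence, because $\{t=0\}$ is null. The first term is $-\iint(t+i\e\ell)^{-1}\dd\nu_2+O(1)$. Since $\nu_2\geq0$, we obtain from (\ref{eq:saddle})
\begin{equation}
\label{eq:blowup}
\liminf_{\e\to0^+}\frac{\Im\Phi(1+i\e)}{\log(1/\e)}>0.
\end{equation}

Suppose that $\oZ=\Re(cW_{n-3})$ is continuous, and put $c'=(2\pi i)^{-3}c$. Let $\rho$ be a real test function on a short interval about $1$. As $\partial_rt_r=\ell>0$, the form $\int\rho(r)(\omega_{n-3})_r\dd r$ is smooth near $N(K)\times N(M)$. Its integral over $N(gK)\times N(M)$ is continuous in $g$ near $I$. The real part of $c$ times this integral agrees with $\int\rho(r)\oZ(r(gK),M)\dd r$ as a distribution in $g$, hence also at $g=I$. Therefore the distributional boundary values of $\Re(c'\Phi)$ near $1$ are given by the continuous function $r\mapsto\oZ(rK,M)$.

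Let $f$ be a continuous function with compact support that agrees with this one near $1$, and put $\Psi(r)=\frac1{\pi i}\int f(r')(r'-r)^{-1}\dd r'$. The real part of $c'\Phi-\Psi$ has boundary values zero near $1$. By Schwarz reflection, $c'\Phi-\Psi$ is bounded there. Continuity of $f$ gives $\Psi(1+i\e)=o(\log(1/\e))$. This contradicts (\ref{eq:blowup}).
\end{proof}

\section{Classification of Bivaluations}
\subsection{General Considerations}
A generalized bivaluation $\oZ$ is \emph{simple} if $\oZ[C,D]=0$ whenever $C$ or $D$ has empty interior. We reduce the classification to this case.

Let $E\subset\R^{n+1}$ be the hyperplane on which the last coordinate vanishes. For $w\in E$, let $\sigma_w$ be the shear $(X',X_n)\mapsto(X',X_n+w\cdot X')$. Every $g\in G$ whose upper left $n\times n$ block $g'$ is invertible has a unique factorization
\begin{equation}
\label{eq:factor}
g=\sigma_w\diag(g',1)\,h,
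\end{equation}
where $h$ fixes $E$ pointwise. If $C\subset E$, then $\oZ[C,D]$ does not depend on $h$, by (i). If also $D\subset E$, then it does not depend on $w$ either, because $\sigma_w^t$ fixes $E$ pointwise. In this case it is a distribution $\oZ'[C,D]$ in $g'$ alone. Conditions (i) and (ii) are inherited, so $\oZ'$ is a generalized bivaluation in dimension $n-1$. We call it the \emph{restriction} of $\oZ$. If $\oZ$ is continuous, then so is $\oZ'$.

\begin{lemma}
\label{le:restriction}
A generalized bivaluation is simple if and only if its restriction vanishes. The restriction of $W_k^{(n)}$ is $W_k^{(n-1)}$ for $k\leq n-1$, and it is zero for $k=n$.
\end{lemma}
\begin{proof}
A simple $\oZ$ clearly has $\oZ'=0$. Conversely, let $\oZ'=0$. The roles of $C$ and $D$ are exchanged by transposing $g$. By (i), it therefore suffices to show that $\oZ[C,D]$ vanishes near $I$ for nested pairs with $C\subset E$. Integrating in $g'$ against a test function supported near the identity leaves a distribution $f_D$ in $w$ near $0$. Put $D_{a,\e}=\diag(1,\ldots,1,\e)\sigma_a^tD$. For small $a$, this cone depends continuously on $a$ and $\e\in[0,1]$, and $D_{a,0}\subset E$. For $\e>0$, condition (i) gives $f_{D_{a,\e}}(w)=f_D(a+\e w)$. If $\vartheta$ is a test function with small support and integral $1$, then (ii) yields
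$$\int f_D(a+\e w)\vartheta(w)\dd w=\langle f_{D_{a,\e}},\vartheta\rangle\longrightarrow\langle f_{D_{a,0}},\vartheta\rangle=0$$
as $\e\to0$, uniformly for small $a$. As a distribution in $a$, the left side tends to $f_D$. Hence $f_D=0$ near $0$.

The second statement is clear for $k=0$ and $k=n$. For the other degrees, let $K,M\subset\R^{n-1}$ be nested and let $M_j\to M$ be smooth bodies in $\Rn$. By Lemma~\ref{le:weyl} and (\ref{eq:factor}), for $g$ near $I$,
$$W_k^{(n)}[K,M_j](g)=W_k^{(n-1)}(K,\pr g^tM_j)=W_k^{(n-1)}[K,\pr\sigma_w^tM_j](g').$$
Since $\pr\sigma_w^tM_j\to M$ uniformly for small $w$, the claim follows from (ii).
\end{proof}

\subsection{Considerations on Simple Bivaluations}
\begin{proposition}
\label{pr:simple}
For $n\geq2$, the space of real, simple generalized bivaluations has the basis $W_n,\Im W_{n-1}$. For $n=1$, it is spanned by $W_1$.
\end{proposition}
\begin{proof}
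Both functionals are simple by Lemma~\ref{le:restriction}, since $W_{n-1}^{(n-1)}$ is real. As $r\to0^+$, we have $W_n(rK,rM)=O(r^{2n})$, whereas by (\ref{eq:area})
\begin{equation}
\label{eq:odd}
r^{2-2n}\Im W_{n-1}(rK,rM)\longrightarrow\frac1{2\pi}\int\!\!\int(u\cdot v)\log|u\cdot v|\dd S_K(u)\dd S_M(v).
\end{equation}
The function $t\log|t|$ is odd and not linear. By the Funk--Hecke theorem it acts non-trivially on the spherical harmonics of some odd degree at least $3$. By Minkowski's existence theorem, the right side of (\ref{eq:odd}) is therefore not identically zero. So the two functionals are independent, and it remains to bound the dimension.

\emph{Leading coefficients.} Let $\oZ\neq0$ be simple. Apply Lemma~\ref{le:expansion} to the valuations $K\mapsto\langle\oZ[K,M],\rho\rangle$. By (i), their coefficients at a point $x$ are the coefficients at $0$ for a translate of $\rho$. Hence there is a unique $j\in\{n-1,n\}$ such that
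$$T_j[K,M]=\lim_{r\to0^+}r^{-j}\oZ[rK,M]$$
exists for all $K,M$ and is not identically zero. As a limit of distributions, it is a distribution on $G_{\{0\},M}$. After testing against $\rho$, the convergence is locally uniform in $(K,M)$. So $\langle T_j[K,M],\rho\rangle$ is a continuous bivaluation that is simple in both arguments, translation invariant in $K$ and translation smooth in $M$. A second application of Lemma~\ref{le:expansion} gives $l\in\{n-1,n\}$ and a non-zero limit
$$T[K,M]=\lim_{r\to0^+}r^{-l}T_j[K,rM].$$
It is a distribution on $\{g_{00}>0\}$. After testing, it is continuous, simple and translation invariant in both bodies, and homogeneous of degrees $j$ and $l$.

Let $\tau_a\in G$ induce the translation $x\mapsto x+a$. Every $g$ with $g_{00}>0$ is uniquely of the form $\lambda\,\tau_b\diag(1,A)\,\tau_a^t$ with $\lambda>0$, $a,b\in\Rn$ and $A\in\GL(n)$. The map $\tau_a^t$ takes $rK$ to $rK_r$, where $K_r=\{x/(1+ra\cdot x):x\in K\}$ tends to $K$. By (i), $T[K,M]$ is thus independent of $a$. In the same way it is independent of $b$. It is independent of $\lambda$ because positive scalars fix all cones. So $T[K,M]$ is a distribution on $\GL(n)$, and
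\begin{equation}
\label{eq:flat}
T[hK,h'M](A)=T[K,M](h'^{\,t}Ah)\qquad\text{for }h,h'\in\GL(n).
\end{equation}
Taking scalar matrices for $h$ or for $h'$ shows that $j=l$.

We show that for each $j$ the possible $T$ lie in a space of dimension at most one. This suffices. Indeed, the coefficient of bidegree $(n-1,n-1)$ depends linearly on $\oZ$, and on its kernel the coefficient of bidegree $(n,n)$ is linear and injective. For $n=1$ only $j=1$ occurs, because points have empty interior.

\emph{The case $j=n$.} By Theorem~\ref{thm:KS}, $T[K,M]$ is $V_n(K)V_n(M)$ times a fixed distribution. By (\ref{eq:flat}), this distribution is a multiple of $|\det A|$.

\emph{The case $j=n-1$.} By Theorem~\ref{thm:KS} and Minkowski's existence theorem, $T[K,M]=T[S_K,S_M]$ for a bilinear map on the signed measures on $S^{n-1}$ with vanishing first moments. After testing, this map is separately weak$^*$ continuous, and it depends only on the odd parts of the measures. By the uniform boundedness principle, there are $c,p$ such that
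\begin{equation}
\label{eq:order}
|\langle T[\sigma,\sigma'],\rho\rangle|\leq c\,\|\sigma\|\,\|\sigma'\|\,\|\rho\|_{C^p}
\end{equation}
for all $\rho$ supported in a fixed compact neighborhood of $I$.

Let $\mathcal E$ be the space of smooth odd densities with vanishing first moments, extended to $\Rn\setminus\{0\}$ with degree $-n-1$. The action of $\GL(n)$ on surface area measures induces the action $(hf)(u)=(\det h)^2f(h^tu)$ on $\mathcal E$. For $f,f'\in\mathcal E$, equation (\ref{eq:flat}) shows that each derivative of $T[f,f']$ along left invariant vector fields has the form $T[\tilde f,f']$. Here $\tilde f\in\mathcal E$ arises from $f$ by a differential operator. By (\ref{eq:order}), all derivatives have order at most $p$. Hence $T[f,f']$ is smooth, and
$$\mathfrak b(f,f')=T[f,f'](I)$$
is continuous in the $C^\infty$ topology. We have $T[f,f'](h)=\mathfrak b(hf,f')=\mathfrak b(f,h^tf')$. By weak$^*$ density, $\mathfrak b$ determines $T$.

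In particular, $\mathfrak b$ is $\operatorname O(n)$ invariant. So the spaces $H_d$ of spherical harmonics of degree $d=3,5,\ldots$ are orthogonal for $\mathfrak b$, and on $H_d$ the form is $\lambda_d$ times the $L^2$ product. Differentiating along $h=\diag(r,1,\ldots,1)$ shows that $u_1\partial_1$ is symmetric for $\mathfrak b$. Thus
$$\lambda_{d+2}\,(u_1\partial_1f,f')_{L^2}=\lambda_d\,(f,u_1\partial_1f')_{L^2}\qquad\text{for }f\in H_d,\ f'\in H_{d+2}.$$
Write $f=|u|^{-n-1-d}P(u)$ with a harmonic polynomial $P\neq0$. The component of $u_1\partial_1f$ in $H_{d+2}$ is $-(n+1+d)$ times that of $u_1^2P$. It is not zero, since the irreducible real polynomial $|u|^2$ divides neither $u_1$ nor $P$. So $\lambda_3$ determines all $\lambda_d$, and hence it determines $T$.
\end{proof}

\subsection{Proof of the Theorem}
We first prove Theorem~\ref{thm:general} by induction. In dimension $0$, condition (i) leaves only the constants. For $n=1$, Lemma~\ref{le:restriction} and Proposition~\ref{pr:simple} give the basis $W_0,W_1$. Let $n\geq2$. By Lemma~\ref{le:restriction}, restriction maps
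$$W_0,\quad\Re W_k,\ \Im W_k\ \ (1\leq k\leq n-2),\quad\Re W_{n-1}$$
to the basis in dimension $n-1$. By Proposition~\ref{pr:simple}, its kernel has the basis $\Im W_{n-1},W_n$. This proves Theorem~\ref{thm:general}.

We turn to the main result. The functionals listed there are continuous, projectively invariant bivaluations by Proposition~\ref{pr:cont}, and the constants are unique by Theorem~\ref{thm:general}. Conversely, let $\oZ$ be a continuous, projectively invariant bivaluation. By Theorem~\ref{thm:general},
$$\oZ=\sum_{k=0}^n\Re(c_kW_k)$$
as generalized bivaluations, with $c_0,c_n\in\R$. Suppose that $c_k\neq0$ for some $1\leq k\leq n-3$, and take the least such $k$. By Lemma~\ref{le:restriction}, repeated restriction gives the continuous bivaluation
$$c_0+\sum_{j=k}^{k+3}\Re\big(c_jW_j^{(k+3)}\big)$$
in dimension $k+3$. The terms with $j>k$ are continuous by Proposition~\ref{pr:cont}. Hence so is the term with $j=k$, which contradicts Proposition~\ref{pr:discont}. This proves the Theorem.

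The symmetry in the Corollary now follows from Proposition~\ref{pr:cont}. If $\oZ$ vanishes whenever $C$ has empty interior, then its restriction is zero, so $\oZ=a\Im W_{n-1}+bW_n$ with $a,b\in\R$. The limit in (\ref{eq:odd}) is non-zero for some $K,M$ and changes sign when $K$ is replaced by $-K$. Therefore $\oZ\geq0$ forces $a=0$ and $b\geq0$.
\hfill\qedsymbol

\end{document}
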